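\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Zd}{{\mathbb Z}^d}
\newcommand{\E}{{\mathbb E}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\br}[1]{\langle #1\rangle}

\title{Critical two-point function and mean-field exponents for
high-dimensional random-cluster models with $1\le q\le 2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We establish mean-field critical behaviour for the random-cluster model on
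$\Zd$ with any real cluster weight $q\in[1,2)$. For sufficiently spread-out
models with $d>6$, and for the nearest-neighbour model in sufficiently high
dimensions, we prove that the phase transition is continuous, that the
triangle condition holds, and that the susceptibility, percolation
probability, magnetisation and cluster size have the exponents of percolation
on a tree. For the spread-out models we also prove that the critical two-point
function is comparable to $|x|^{2-d}$, that the correlation length exponent is
$\frac12$, and that the one-arm probability is comparable to $n^{-2}$. The
required range or dimension does not depend on $q$. The proof uses no lace
expansion. It rests on inequalities obtained by exploring the cluster of a
ghost site in continuous time.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Critical random-cluster models}

The random-cluster model with cluster weight $q$ is Bernoulli percolation when
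$q=1$, and represents the Ising and Potts models when $q=2,3,\dots$. Its phase
transition on $\Zd$ is conjectured to be continuous for $q<Q(d)$ and
discontinuous for $q>Q(d)$, with $Q(d)=2$ for $d\ge6$
\cite[Chapters~6--7]{Gri06}. For $1\le q<2$ and $d>6$, the critical exponents
should be those of percolation on a tree. In particular, the critical
two-point function should decay like $|x|^{2-d}$. The threshold $q=2$ is known
on the complete graph \cite{BGJ96}. It is also known that $Q(2)=4$
\cite{DST17,DGHMT21}, and that the transition is discontinuous for each
integer $q\ge3$ in high dimensions \cite{BC03}.

The two ends of the interval $[1,2]$ are well understood in high dimensions.
For percolation, Hara and Slade \cite{HS90} used the lace expansion to verify
the triangle condition, which determines several exponents \cite{AN84,BA91}.
Hara, van der Hofstad and Slade \cite{HHS03} found the asymptotics of the
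critical two-point function for spread-out percolation with $d>6$, by a method
which also covers self-avoiding walk, lattice trees and lattice animals.
Nearest-neighbour percolation is treated in \cite{Hara08,FH17}, and the
one-arm exponent in \cite{KN11}. For the Ising model, see
\cite{AF86,Sak07,EGPS25}. Methods which avoid the lace expansion have been
developed in \cite{DP24,DMPS26}.

For percolation these works rely on the BK inequality, and for the Ising model
on random currents or on inequalities for spins. The BK inequality is false
for $q>1$, and there are no spins when $1<q<2$. For these values of $q$ we
know of no published proof, in any dimension $d\ge3$, that the transition is
continuous or that a critical exponent exists. Continuity for $q=1$ has
recently been settled in all dimensions through the Kozma--Nitzan inequality
(see \cite{Gou26} for the history), and that inequality holds for all $q\ge1$
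\cite{JLS26}. It cannot by itself give continuity, which fails for large $q$.

Our aim is to fill in the interval $1<q<2$ in high dimensions.

\subsection{Main results}

Let $V$ be a finite set. Let $K=(K_{uv})_{u,v\in V}$ be symmetric and
nonnegative with zero diagonal, and let $h\in[0,\infty)^V$. We add a
\emph{ghost} site $g$ and put $K_{ug}=h_u$. The random-cluster measure gives a
set $\omega$ of edges on $V\cup\{g\}$ the probability
\begin{equation}
 \phi(\omega)=\frac1Z\,q^{k(\omega)}\prod_{e\in\omega}(e^{qK_e}-1),
\end{equation}
where $k(\omega)$ counts the clusters not containing $g$. Thus the usual edge
parameter is $1-e^{-qK_e}$. We write $\phi[\,\cdot\,]$ for expectation and
$\cC(x)$ for the cluster of $x$.

On $\Zd$ we take $K_{uv}=\beta J(v-u)$. In the \emph{spread-out model}, $J$ is
the uniform probability distribution on $\{x:0<\|x\|_\infty\le L\}$. In the
\emph{nearest-neighbour model}, it is uniform on the $2d$ unit vectors. On
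$\Lambda_n=[-n,n]^d\cap\Zd$, the free measure has $h=0$, and the wired measure
$\phi^1_{\Lambda_n,\beta}$ has $h_u=\sum_{v\notin\Lambda_n}K_{uv}$. Their
limits as $n\to\infty$ are $\phi^0_\beta$ and $\phi^1_\beta$. Let
\[
 \tau_\beta(x)=\phi^0_\beta(0\con x),\qquad
 \chi(\beta)=\sum_x\tau_\beta(x),\qquad
 \theta^i(\beta)=\phi^i_\beta(|\cC(0)|=\infty),
\]
and let $\beta_c=\inf\{\beta:\theta^1(\beta)>0\}$. The \emph{magnetisation}
$M(\beta,h)$ is the increasing limit of $\phi(0\con g)$ on $\Lambda_n$ with
constant field $h$. We write $|x|$ for the Euclidean norm, and $\asymp$ for
equality up to positive multiplicative constants.

\begin{theorem}\label{thm-two}
Let $d>6$. There is an $L_0=L_0(d)$ such that, for the spread-out model with
$L\ge L_0$ and any $q\in[1,2]$,
\begin{equation}\label{e:main}
 \tau_{\beta_c}(x)\asymp\frac1{L^2(L+|x|)^{d-2}}\qquad(x\ne0).
\end{equation}
Moreover, for $\frac12\le\beta<\beta_c$ and $x\neq0$,
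\begin{equation}\label{e:near}
 \tau_\beta(x)\le\frac{Ce^{-c\sqrt{\beta_c-\beta}\,|x|/L}}{L^2(L+|x|)^{d-2}},
 \qquad
 \frac1{\chi(\beta)}\sum_y|y|^2\tau_\beta(y)\asymp\frac{L^2}{\beta_c-\beta}.
\end{equation}
All constants depend only on $d$.
\end{theorem}

\begin{theorem}\label{thm-exp}
There is an absolute constant $d_0$ such that the following hold for the
nearest-neighbour model with $d\ge d_0$, and for the spread-out model with
$d>6$ and $L\ge L_0(d)$.

\noindent
(a) Let $1\le q\le2$. The triangle condition
$(\tau_{\beta_c}*\tau_{\beta_c}*\tau_{\beta_c})(0)<\infty$ holds, and for
$\beta<\beta_c$ and $n\ge1$,
\begin{equation}\label{e:gamma}
 \frac1{\beta_c-\beta}\le\chi(\beta)\le\frac2{\beta_c-\beta},\qquad
 \phi^0_{\beta_c}(|\cC(0)|\ge n)\asymp n^{-1/2}.
\end{equation}
(b) Let $1\le q<2$. Then $\theta^1(\beta_c)=0$. More precisely, for
$\beta_c\le\beta\le\beta_c+1$ and $0<h\le1$,
\begin{equation}\label{e:eos}
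 \theta^0(\beta)\asymp\theta^1(\beta)\asymp\beta-\beta_c,\qquad
 M(\beta,h)\asymp\sqrt h+\beta-\beta_c,
\end{equation}
with constants depending on $J$ and $q$.
\end{theorem}

\begin{theorem}\label{thm-arm}
For the spread-out model with $d>6$, $L\ge L_0(d)$ and $1\le q<2$,
\begin{equation}
 \phi^0_{\beta_c}(0\con\Lambda_n^c)\asymp
 \phi^1_{\Lambda_n,\beta_c}(0\con g)\asymp(L/n)^2\qquad(n\ge L),
\end{equation}
with constants depending on $d$ and $q$.
\end{theorem}

Since $d_0$ does not depend on $q$, Theorem~\ref{thm-exp}(b) proves the
continuity half of the conjecture $Q(d)=2$, for $d\ge d_0$ and $q\geq 1$. The
restriction $q<2$ in \eqref{e:eos} is necessary: for the Ising model the
powers are $(\beta-\beta_c)^{1/2}$ and $h^{1/3}$ \cite{AF86}.

We do not prove that $|x|^{d-2}\tau_{\beta_c}(x)$ converges, as is shown in
\cite{HHS03} for $q=1$. For the nearest-neighbour model we do not prove
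pointwise bounds, and we have not computed $d_0$.

We use the following known facts, valid for $q\ge1$. The measure $\phi$
satisfies the FKG inequality and increases stochastically with $K$ and $h$.
Given a cluster, the configuration on the remaining sites is again a
random-cluster configuration. Also $\phi^0_\beta=\phi^1_\beta$ for all but
countably many $\beta$, so that
\begin{equation}\label{e:0vs1}
 \theta^0(\beta)\le\theta^1(\beta)\le\theta^0(\beta')\qquad(\beta<\beta').
\end{equation}
For these, see \cite[Chapters~3--5]{Gri06}. Finally, we use the sharpness
theorem of \cite{DRT19}: $\tau_\beta$ decays exponentially for
$\beta<\beta_c$, and $\theta^1(\beta)\ge c(\beta-\beta_c)$ for $\beta$
slightly above $\beta_c$.

\subsection{Overview of the proof}

The theorems will be deduced in Section~\ref{sec-main} from five propositions,
which we now state. Throughout, $1\le q\le2$.

The first proposition concerns an arbitrary finite set $V$. Write
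$\partial_v=\partial/\partial h_v$, and let
\[
 m_x=m_x(K,h)=\phi(x\con g),\qquad \kappa_{xy}=\partial_ym_x,\qquad
 \Gamma_{xyz}=-\partial_y\partial_zm_x .
\]
For a function $\zeta\ge0$ on subsets of $V$, let
$N_\zeta=\phi[\sum_\cK\zeta(\cK)]$, where the sum is over the clusters not
containing $g$.

\begin{prop}\label{p-ineq}
(i) $\kappa_{xy}\ge0$ and $\Gamma_{xyz}\ge0$.

\noindent
(ii) If $K'\geq 0$ is a second set of couplings, then coordinatewise
\begin{equation}\label{e:comp}
 m(K+K',h)\le m\big(K,\,h+K'm(K+K',h)\big).
\end{equation}
(iii) For every $\zeta\geq 0$,
\begin{equation}\label{e:cubic}
 (2-q)\Big|\sum_v\partial_vN_\zeta\Big|^3
 \le (N_{\zeta^{3/2}})^2\sum_{x,y,z}\Gamma_{xyz}.
\end{equation}
\end{prop}

For $q=2$, part (i) is the GHS inequality \cite{GHS70}. It is false for every
$q>2$, by \eqref{e:G0} below. Part (ii) is a nonlinear relative of the
inequalities of \cite{Sim80,Lieb80,AB87}. Part (iii) makes the concavity of
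the magnetisation quantitative, and is what separates $q<2$ from $q=2$.

From (i) and (ii) we recover the differential inequalities which Aizenman and
Newman \cite{AN84} proved for percolation. Let $I(x)=\delta_{0,x}$, and define
\[
 F=J*\tau_\beta,\qquad H(x)=5\tau_\beta(x)(\tau_\beta*F)(x),\qquad
 \epsilon(\beta)=\sum_xH(x).
\]
Thus $\epsilon(\beta)$ is a multiple of the open triangle diagram. It
increases with $\beta$. A prime on $F$ or $\chi$ denotes $d/d\beta$.

\begin{prop}\label{p-diff}
On $[0,\beta_c)$, the map $\beta\mapsto\tau_\beta\in\ell^1(\Zd)$ is locally
Lipschitz, and $\chi(\beta)\ge(\beta_c-\beta)^{-1}$. If also $\beta\le2$, then
\begin{gather}
 \tfrac15\beta F\le\tau_\beta\le I+\beta F,\label{e:tauF}\\
 F*F-F*H*\tau_\beta\le F'\le F*F,\qquad
 (1-\epsilon)\chi^2\le\chi'\le\chi^2,\label{e:diff}
\end{gather}
where \eqref{e:diff} holds for almost every $\beta$.
\end{prop}

Duminil-Copin, Markar, Panis and Slade \cite{DMPS26} analyse inequalities of
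this type through the random walk with step distribution
\[
 p=F/\chi ,
\]
and we adopt this point of view. Their general theorem bounds the two-point
function by $|x|^{2-d+\alpha}$, with a small loss $\alpha>0$. To avoid the
loss we must show that $p$ lives exactly on the scale
\[
 \xi=L\sqrt\chi .
\]
For this we bound the flux out of a half-space, an idea used for percolation
in \cite{HMS23,DP24,PS26}. Let $\tau_S(x,y)$ be the two-point function of the
free measure on $S\subset\Zd$, taken to be zero unless $x,y\in S$. Let
$\HH=\{x:x_1\ge0\}$ and $B=\{x:0\le x_1\le L\}$, and put
\[
 \varphi_\beta(n)=\sum_{u\in\HH,\,v\notin\HH}\tau_\HH(ne_1,u)K_{uv},\qquad
 \Phi(\beta)=\sup_{z\in\HH}\sum_{u\in B}\tau_\HH(z,u).
\]
The first of these is the quantity of \cite{DT16}, for a half-space. With
$\br x=1+|x|/L$ and $U_a(x)=L^{-d}\br x^{a-d}$, our bootstrap hypothesis is
\begin{equation}\label{e:hyp}
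 \beta<\beta_c,\qquad\beta\le2,\qquad\tau_\beta\le I+AU_2,\qquad
 \Phi(\beta)\le A .
\end{equation}
If it holds at $\beta$, then it holds at all smaller values. Constants $c,C$
do not depend on $A,L,q,\beta$, unless a subscript indicates otherwise.

\begin{prop}\label{p-half}
Consider the spread-out model with $d>6$. If \eqref{e:hyp} holds and $L$ is
large depending on $d$ and $A$, then $\epsilon(\beta)\le C_AL^{-d}$ and
\begin{gather}
 \Phi(\beta)\le C,\qquad\varphi_\beta(n)\le Ce^{-cn/\xi},\label{e:flux}\\
 \sum_xp(x)e^{c|x|/\xi}\le C,\qquad
 \sup_n\sum_{x:x_1=n}p(x)\le C/\xi.\label{e:scale}
\end{gather}
\end{prop}

The next proposition closes the bootstrap. It is proved by following each
Fourier mode of $p$ as $\beta$ increases.

\begin{prop}\label{p-four}
(i) Under the assumptions of Proposition~\ref{p-half},
$F(x)\le CU_2(x)e^{-c|x|/\xi}$.

\noindent
(ii) If those assumptions hold for all $\beta<\beta_c$, then
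$\tau_{\beta_c}\ge cU_2$.

\noindent
(iii) Consider the nearest-neighbour model with $d$ large. If $\beta<\beta_c$,
$\beta\le2$ and $\epsilon(\beta)\le\frac1{288}$, then $\epsilon(\beta)\le C/d$,
with $C$ an absolute constant.
\end{prop}

The last proposition converts the triangle bound into exponents.

\begin{prop}\label{p-exp}
Suppose that $\beta_c\le2$, and that $\epsilon(\beta)\le\frac12$ for all
$\beta<\beta_c$. Then \eqref{e:gamma} holds. If $q<2$, then also
$M(\beta,h)\le C_q\sqrt h$ for all $\beta<\beta_c$ and $h>0$.
\end{prop}

Propositions~\ref{p-ineq} and~\ref{p-diff} are proved in
Section~\ref{sec-expl}. Propositions~\ref{p-half}, \ref{p-four}
and~\ref{p-exp} are proved in Sections~\ref{sec-half}, \ref{sec-four}
and~\ref{sec-exp}.

\section{Proof of the main results}\label{sec-main}

\begin{proof}[Proof of Theorem~\ref{thm-two}]
We use a forbidden-interval argument, as in \cite[Section~2]{HHS03}. Let
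\[
 f(\beta)=\max\Big\{\frac\beta2,\ \frac{\Phi(\beta)}A,\
 \sup_{x\ne0}\frac{\tau_\beta(x)}{AU_2(x)}\Big\}.
\]
This is continuous on $[0,\beta_c)$. For the last entry, we use continuity of
each $\tau_\beta(x)$ and exponential decay, which is uniform on compact
subintervals. For $\Phi$, Lemma~\ref{l-two}(a) below gives
$0\le\Phi(\beta')-\Phi(\beta)\le(\beta'-\beta)\chi(\beta')^2$ when
$\beta<\beta'$.

Suppose that $f(\beta)\le1$. Then \eqref{e:hyp} holds. By
Propositions~\ref{p-half} and~\ref{p-four}(i) and \eqref{e:tauF}, the last two
entries of $f$ are at most $C/A$ for large $L$. We fix $A\ge2$, depending only
on $d$, with $C/A\le\frac12$. Integration of \eqref{e:diff} gives
\begin{equation}\label{e:betabd}
 (1-\epsilon(\beta))\beta\le1-1/\chi(\beta)\le1,
\end{equation}
so $\beta\le\frac32$ for large $L$. Hence $f(\beta)\le\frac34$. Since
$f(0)\le\frac12$, continuity forces $f\le\frac34$ on all of $[0,\beta_c)$.

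Thus \eqref{e:hyp} holds for every $\beta<\beta_c$, and
$\epsilon(\beta)\le\frac12$. By Proposition~\ref{p-exp},
$\xi\asymp L(\beta_c-\beta)^{-1/2}$. Now \eqref{e:near} follows from
\eqref{e:tauF}, \eqref{e:scale} and Proposition~\ref{p-four}(i). The function
$\beta\mapsto\tau_\beta(x)$ is a supremum of continuous increasing functions,
so it is left-continuous. This gives the upper bound in \eqref{e:main}. The
lower bound is Proposition~\ref{p-four}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-exp}]
We have just verified the hypotheses of Proposition~\ref{p-exp} for the
spread-out model. For the nearest-neighbour model they follow in the same way
from Proposition~\ref{p-four}(iii) and \eqref{e:betabd}, using
$f=\max\{\beta/2,288\epsilon(\beta)\}$. Since $I\le\tau_\beta\le I+2F$,
\begin{equation}\label{e:tri}
 \tau_\beta^{*3}(0)\le1+6(\tau_\beta*\tau_\beta*F)(0)
 =1+\tfrac65\epsilon(\beta)\le2 .
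\end{equation}
Letting $\beta\uparrow\beta_c$ completes the proof of (a).

For (b), let $b<\beta_c\le\beta$ and $M=M(\beta,h)$. By \eqref{e:comp} and
Proposition~\ref{p-exp},
\[
 M\le M\big(b,h+(\beta-b)M\big)\le C_q\sqrt{h+(\beta-b)M}.
\]
Letting $b\uparrow\beta_c$ gives $M\le C_q(\sqrt h+\beta-\beta_c)$.

Given the edges not incident to $g$, a cluster of size $n$ is joined to $g$
with probability $(e^{qhn}-1)/(e^{qhn}-1+q)\ge hn/(1+hn)$. These edges
dominate the configuration with $h=0$. Therefore $M\ge\theta^0(\beta)$ and
$M\ge\frac12\phi^0_{\beta_c}(|\cC(0)|\ge1/h)\ge c\sqrt h$. In particular,
$\theta^0(\beta)\le C_q(\beta-\beta_c)$. By \eqref{e:0vs1} the same bound holds
for $\theta^1$, including at $\beta_c$. The remaining lower bounds follow from
sharpness and \eqref{e:0vs1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-arm}]
Let $\pi(n)=\phi^1_{\Lambda_n,\beta_c}(0\con g)$, for real $n\ge L$. This is at
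least the free one-arm probability. For the lower bound, choose $\beta$ with
$\xi=C_1n$. By \eqref{e:tauF} and \eqref{e:scale},
$\sum_{x\notin\Lambda_n}\tau_\beta(x)\ge\chi/2$ if $C_1$ is large. Also
$\phi^0_\beta[|\cC(0)|^2]\le\chi^3$, by Lemma~\ref{l-two}(c). The
Cauchy--Schwarz inequality gives
$\phi^0_\beta(0\con\Lambda_n^c)\ge1/(4\chi)\ge c(L/n)^2$.

For the upper bound, let $\beta=\beta_c-C_2(L/n)^2$, with $n/L$ large enough
that $\beta\ge\frac12$ and $n\ge4L$. By \eqref{e:flux}, we can choose $C_2$ so
that $2d\varphi_\beta(\lfloor n/4\rfloor)\le\frac1{16}$. Under the wired
measure, $m_x\le\pi(n/2)$ for $x\in\Lambda_{n/2}$. We apply \eqref{e:comp} to
this measure, with $K$ the restriction of $\beta J$ to $Q=\Lambda_{n/4}$. The
resulting field at $u\in Q$ is at most
$\pi(n/2)[\beta_c-\beta+\sum_{v\notin Q}\beta J(v-u)]$. By the concavity bound
\eqref{e:conc} below and Proposition~\ref{p-exp},
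\[
 \pi(n)\le C_q\sqrt{(\beta_c-\beta)\pi(n/2)}+\tfrac1{16}\pi(n/2)
 \le\tfrac18\pi(n/2)+C_q(L/n)^2 .
\]
Iteration shows that $n^2\pi(n)\le C_qL^2$.
\end{proof}

\section{Exploration of the ghost cluster}\label{sec-expl}

In this section $V$ is finite and $t=q-1\in[0,1]$. All finite-volume
quantities are continuous in $q$, so we may assume that $t>0$.

\subsection{The exploration process}

An \emph{observable} is a function $X$ of the partition of $V\cup\{g\}$ into
clusters. Increasing $K_e$ by $\alpha$, for an edge $e=uv$, has the same
effect as adding a parallel edge of weight $q\alpha+O(\alpha^2)$. Opening that
edge lowers $k$ by one unless $u\con v$. Hence
\[
 \frac{\partial}{\partial K_e}\big(Z\phi[X]\big)
 =Z\phi\big[(1+t\one_{u\con v})X(\omega\cup e)\big].
\]
Let $\phi^e$ be the measure with $u$ and $v$ identified. Its density with
respect to $\phi$ is proportional to $1+t\one_{u\con v}$. We obtain two
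formulas:
\begin{align}
 \frac{\partial}{\partial K_e}\phi[X]
 &=\phi[X(\omega\cup e)-X(\omega)]+t\,{\rm Cov}(X,\one_{u\con v})
 \label{e:D1}\\
 &=\big(1+t\phi(u\con v)\big)\big(\phi^e[X]-\phi[X]\big).\label{e:D2}
\end{align}

A \emph{state} is a pair $\sigma=(W,h)$ with $W\subset V$ and
$h\in[0,\infty)^W$. Let $\phi_\sigma$ be the measure on $W$ with field $h$,
where the sites of $V\setminus W$ are regarded as part of the ghost. Let
$\cG\supset V\setminus W$ be the set of sites connected to $g$. We regard $m$,
$\kappa$ and $\Gamma$ as functions of the state, with $m_x=1$ and
$\partial_x=0$ for $x\notin W$. For $v\in W$, put
\[
 \rho_v=\partial_v\log Z=1+tm_v .
\]
It follows that $\kappa$ and $\Gamma$ are symmetric in their indices. By
\eqref{e:D1} and FKG,
\begin{equation}\label{e:kap}
 \kappa_{xy}\ge\phi_\sigma(x\con y,\ x\notin\cG)\ge0,\qquad
 \kappa_{xy}(W,0)=\tau_W(x,y).
\end{equation}

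Identification of $v$ with $g$ produces the state
$\sigma^v=(W\setminus\{v\},h+K_{v\,\cdot})$. For a function $Y$ of the state,
smooth in $h$, define
\[
 \Delta_vY(\sigma)=Y(\sigma^v)-Y(\sigma),\qquad
 \cL_vY=\rho_v\Delta_vY-\partial_vY .
\]
Then \eqref{e:D2} says that $\cL_v\phi_\sigma[X]=0$ for every observable $X$.

Fix an order on $V$. The \emph{exploration} $(\sigma_s)$ is the following
Markov process. The \emph{active site} $v=v_s$ is the first site with $h_v>0$.
Its field decreases at unit speed, and at rate $\rho_v$ the state jumps to
$\sigma^v$. The process stops at the time $T$ when $h=0$. There are at most
$|V|$ jumps, and $T$ is bounded. This combination of a decreasing field with
random pinning is close to the negative-fields localisation of Chen and Eldan
\cite{CE22}. Dynkin's formula reads
\begin{equation}\label{e:dyn}
 \E Y(\sigma_T)-Y(\sigma_0)=\E\int_0^T\cL_{v_s}Y(\sigma_s)\,ds .
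\end{equation}
In particular, $\phi_{\sigma_s}[X]$ is a martingale, and $V\setminus W_T$ has
the law of $\cG$ under $\phi_{\sigma_0}$. Applying \eqref{e:dyn} to
$Y=\one_{z\notin W}\phi_\sigma[X]$ gives, for $z\in W_0$,
\begin{equation}\label{e:jump}
 \E\int_0^T\one_{v_s=z}\,\rho_z\,\phi_{\sigma_s^z}[X]\,ds
 =\phi_{\sigma_0}[X\one_{z\in\cG}].
\end{equation}

\subsection{Proof of Proposition~\ref{p-ineq}}

Fix $v\in W$, and write $\rho=\rho_v$ and
$a_x=\Delta_vm_x=\kappa_{xv}/\rho\ge0$. Since $\partial_z$ commutes with
$\Delta_v$, and $\partial_z\rho=t\rho a_z$, we have
\begin{equation}\label{e:comm}
 \cL_v\partial_zY=\partial_z\cL_vY-t\rho a_z\Delta_vY .
\end{equation}
With $Y=m_x$ this gives $\cL_v\kappa_{xy}=-t\rho a_xa_y$, that is,
\begin{equation}\label{e:dk}
 -\rho\Delta_v\kappa_{xy}=\Gamma_{xyv}+t\rho a_xa_y .
\end{equation}
Next we take $Y=\kappa_{xy}$. Using $\partial_za_x=\Delta_v\kappa_{xz}$ and
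then \eqref{e:dk}, we find
\begin{align}
 \cL_v\Gamma_{xyz}
 &=t^2\rho a_xa_ya_z+t\rho\,(a_x\Delta_v\kappa_{yz}+a_y\Delta_v\kappa_{xz}
   +a_z\Delta_v\kappa_{xy})\nonumber\\
 &=-t\,(a_x\Gamma_{vyz}+a_y\Gamma_{xvz}+a_z\Gamma_{xyv})-2t^2\rho a_xa_ya_z .
 \label{e:LG}
\end{align}
We also need $\Gamma$ at $h=0$. Write $h(\cK)=\sum_{x\in\cK}h_x$. Summation
over the ghost edges gives
$Z(h)/Z(0)=\phi_{(W,0)}[\prod_\cK(e^{qh(\cK)}+t)/q]$. Since
\[
 \log\frac{e^{qu}+t}q=u+\frac t2u^2-\frac{t(1-t)}6u^3+O(u^4),
\]
and $\sum_\cK h(\cK)$ is not random, it follows that for $x,y,z\in W$,
\begin{equation}\label{e:G0}
 \Gamma_{xyz}(W,0)=(2-q)\,\phi_{(W,0)}(x\con y\con z).
\end{equation}

\smallskip\noindent\emph{Proof of (i).}
We transport a vector $f\in[0,\infty)^V$ along the exploration. The path $f_s$
is continuous, and only its coordinate at the active site $v$ moves, according
to
\begin{equation}\label{e:transp}
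 \frac d{ds}f_s(v)=t\sum_xa_xf_s(x).
\end{equation}
Thus $f_s$ remains nonnegative and bounded. Transport three vectors
$f,f',f''$, and consider
$\Gamma(f,f',f'')=\sum_{x,y,z}\Gamma_{xyz}f(x)f'(y)f''(z)$. The motion of the
vectors cancels the first term of \eqref{e:LG}, and the second term is
nonpositive. So $\Gamma(f_s,f'_s,f''_s)$, evaluated at $\sigma_s$, is a
supermartingale. By \eqref{e:G0},
\begin{equation}\label{e:Glow}
 \Gamma(f,f',f'')\ge(2-q)\,\E\,\phi_{\sigma_T}
 \Big[\sum_{\cK\not\ni g}f_T(\cK)f'_T(\cK)f''_T(\cK)\Big]\ge0 .
\end{equation}
With \eqref{e:kap}, this proves (i). We record three consequences. For
$h'\ge0$,
\begin{equation}\label{e:conc}
 m(W,h+h')\le m(W,h)+\kappa(W,h)h',\qquad
 \kappa_{xy}\le\tau_W(x,y),\qquad\Delta_v\kappa_{xy}\le0 .
\end{equation}
The last of these comes from \eqref{e:dk}.

\smallskip\noindent\emph{Proof of (iii).}
By \eqref{e:comm}, $\cL_v\partial_zN_\zeta=-ta_z\partial_vN_\zeta$. Hence
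$\sum_zf_s(z)\partial_zN_\zeta(\sigma_s)$ is a martingale. At $h=0$,
\eqref{e:D1} gives $\partial_zN_\zeta=-\phi[\zeta(\cC(z))]$ for $z\in W$.
Starting from $f\equiv1$, we get
\[
 -\sum_z\partial_zN_\zeta=\E\,\phi_{\sigma_T}
 \Big[\sum_{\cK\not\ni g}\zeta(\cK)f_T(\cK)\Big].
\]
Now apply H\"older's inequality with exponents $\frac32$ and $3$, and use
\eqref{e:Glow} and $\E N_{\zeta^{3/2}}(\sigma_T)=N_{\zeta^{3/2}}(\sigma_0)$.

\smallskip\noindent\emph{Proof of (ii).}
We run the exploration for the couplings $K+K'$, to which $m,\rho,a$ now
refer. Given $\sigma=(W,h)$, let $\tilde h_u=h_u+\sum_{y\in W}K'_{uy}m_y$. Let
$\tilde m,\tilde\kappa,\tilde\rho,\tilde a$ refer to the couplings $K$ and the
state $(W,\tilde h)$. We regard them as functions of $\sigma$.

A jump at $v$ changes $\tilde h$ to $\tilde h+K_{v\,\cdot}+K'a$, because
$m_v+a_v=1$. By \eqref{e:conc} and the chain rule,
\[
 \Delta_v\tilde m_x\le\tilde a_x+(\tilde\kappa K'a)_x,\qquad
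 \partial_v\tilde m_x=\tilde\rho\,\tilde a_x+\rho\,(\tilde\kappa K'a)_x .
\]
Therefore $Y_x=\tilde m_x-m_x$ satisfies
$\cL_vY_x\le(\rho-\tilde\rho)\tilde a_x=-t\tilde a_xY_v$. Transport $f\ge0$ by
\eqref{e:transp}, with $\tilde a$ in place of $a$. Then
$\sum_xf_s(x)Y_x(\sigma_s)$ is a supermartingale. It vanishes at time $T$,
since $h=0$ implies $\tilde h=0$. Hence $Y\ge0$, which is \eqref{e:comp}.\qed

\subsection{Inequalities for the two-point function}

Now let $h=0$, and regard $\tau(x,y)=\phi(x\con y)$ as a matrix. We write
$\tau^K$ to display the couplings. Let $P(x_1,\dots,x_j)$ be the probability
that $x_1,\dots,x_j$ lie in one cluster. Note that $\cC(o)$ has the law of
$\cG$ in the state $(V\setminus\{o\},K_{o\,\cdot})$. We call the exploration
started in this state the exploration \emph{from $o$}.

\begin{lemma}\label{l-two}
(a) $\tau^{K+K'}\le\tau^K+\tau^KK'\tau^{K+K'}$.

\noindent
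(b) Suppose that $\sum_uK_{uv}\le2$ for all $v$. Then $\tau K\le5\tau$, and for
$D\subset V$,
\begin{equation}\label{e:remove}
 \tau(x,y)-\tau_{V\setminus D}(x,y)\le5\sum_{b\in D}\tau(x,b)\tau(b,y).
\end{equation}
(c) The tree-graph bounds hold. With $\sum_{\rm cyc}$ the sum over cyclic
permutations of $x,y,w$,
\[
 P(o,x,y)\le\sum_z\tau(o,z)\tau(z,x)\tau(z,y),\qquad
 P(o,x,y,w)\le\sum_{\rm cyc}\sum_zP(o,z,w)\tau(z,x)\tau(z,y).
\]
(d) Assume the hypothesis of (b). Let $o\in S\subset V$, and put
$\mu_u(x)=\sum_{v\in V\setminus S}K_{uv}\tau(v,x)$. Then
\begin{multline}\label{e:rev}
 \tau(o,x)-\tau_S(o,x)\ge\sum_u\tau_S(o,u)\mu_u(x)\\
 -5\sum_{z,u,b}\tau_S(o,z)\tau_S(z,u)\mu_u(b)
 \Big[\tau_S(z,b)+\sum_{u'}\tau_S(z,u')\mu_{u'}(b)\Big]\tau(b,x).
\end{multline}
\end{lemma}

\begin{proof}
(a) Let $x\ne y$, and treat $y$ as the ghost. By \eqref{e:comp},
$\tau^{K+K'}(x,y)$ is at most the value of $m_x$ on $V\setminus\{y\}$ with
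couplings $K$ and field $K_{y\,\cdot}+(K'\tau^{K+K'})(\cdot,y)$. Now use
\eqref{e:conc}.

(b) Let $x\ne b$, and condition on the edges not incident to $b$. Let
$\alpha\le2$ be the sum of $K_{ub}$ over the sites $u$ that these edges
connect to $x$. The conditional probability of $x\con b$ is
$(e^{q\alpha}-1)/(e^{q\alpha}-1+q)\ge\alpha/3$. Hence
$(\tau K)(x,b)\le\phi[\alpha]+2\tau(x,b)\le5\tau(x,b)$. This is trivially true
also for $x=b$. For $x\in D$, \eqref{e:remove} is trivial. For $x\notin D$,
apply (a) with $K'$ consisting of the edges that meet $D$, and use
$\tau K\le5\tau$.

(c) Explore from $o$. We have $a_x\le\tau(v,x)$, and
\[
 \cL_v(m_xm_y)=\rho a_xa_y,\qquad
 \cL_v(m_xm_ym_w)\le\rho\sum_{\rm cyc}a_xa_y\,m_w(\sigma^v).
\]
Apply \eqref{e:dyn} and \eqref{e:jump}. The integrals are bounded by the terms
$z\ne o$, and the initial values by the terms $z=o$.

(d) Explore from $o$ in the model on $S$. This also defines a state of the
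model on $V$, in which the sites outside $S$ accumulate field but are never
active. The function $m_x$ of the latter model has drift
$(\rho^S_v-\rho_v)\Delta_vm_x\le0$, where $\rho^S_v\le\rho_v$ is the jump rate
in $S$. Let $D$ be the final explored set, which has the law of $\cC(o)$ in
$S$. Let $h_v=\one_{v\notin S}\sum_{u\in D}K_{uv}$. Then
$\tau(o,x)\ge\E\,m_x(V\setminus D,h)$, and so
\[
 \tau(o,x)-\tau_S(o,x)\ge
 \E\int_0^1\sum_vh_v\,\kappa_{vx}(V\setminus D,\lambda h)\,d\lambda .
\]
By \eqref{e:kap} and \eqref{e:remove}, in any state
\[
 \kappa_{vx}\ge\phi_\sigma[\tau_{V\setminus\cG}(v,x)]
 \ge\tau(v,x)-5\sum_bm_b\,\tau(v,b)\tau(b,x).
\]
Here $\sum_vh_v\tau(v,b)=\sum_{u\in D}\mu_u(b)$. Also
$m_b\le\one_{b\in D}+\sum_{u'\in D}\mu_{u'}(b)$, by \eqref{e:conc}. Averaging
over $D$ and using (c) in $S$ gives \eqref{e:rev}.
\end{proof}

For $\beta<\beta_c$, the lemma extends to infinite subsets of $\Zd$ by
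monotone convergence.

\begin{proof}[Proof of Proposition~\ref{p-diff}]
By (a), $0\le\tau_{\beta'}-\tau_\beta\le(\beta'-\beta)\tau_\beta*J*\tau_{\beta'}$
for $\beta\le\beta'$. This gives the Lipschitz property and the upper bounds in
\eqref{e:tauF} and \eqref{e:diff}. In finite volume, it bounds the row sums of
$\tau_{\beta'}$ uniformly if $(\beta'-\beta)\chi(\beta)<1$. Since $\chi=\infty$
above $\beta_c$, we get $\chi(\beta)\ge(\beta_c-\beta)^{-1}$. The lower bound in
\eqref{e:tauF} is (b). Finally, in finite volume, \eqref{e:D1} and FKG give
\[
 \frac d{d\beta}\tau(x,y)\ge\sum_{u,v}J(v-u)\,
 \phi\big[\one_{u\in\cC(x)}\tau_{V\setminus\cC(x)}(v,y)\big].
\]
We insert \eqref{e:remove} and (c), integrate in $\beta$, and pass to infinite
volume. The result is
$\frac d{d\beta}\tau_\beta\ge\tau_\beta*(J-H)*\tau_\beta$ almost everywhere.
Convolution with $J$ completes the proof.
\end{proof}

\section{Half-space estimates}\label{sec-half}

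Here we prove Proposition~\ref{p-half}. We use the convolution bounds
\[
 U_a*U_b\le CU_{a+b}\quad(a,b>0,\ a+b<d),\qquad
 U_a*U_b\le CU_b\quad(a<0<b<d).
\]
They follow from \cite[Proposition~1.7(i)]{HHS03} on dividing $\Zd$ into cubes
of side $L$. Under \eqref{e:hyp}, they give
\begin{equation}\label{e:Hbd}
 F\le C_AU_2,\qquad\tau_\beta*F\le C_AU_4,\qquad H\le C_AL^{-d}(I+U_{6-d}).
\end{equation}
Since $d>6$, it follows that $\epsilon(\beta)\le C_AL^{-d}$. For
$\beta\le\frac12$, the remaining assertions follow directly from
$\tau_\beta\le\sum_n2^{-n}J^{*n}$. We therefore assume that
$\frac12\le\beta\le2$.

\subsection{Decomposition at the lowest level}

Let $\chi_S(x)=\sum_y\tau_S(x,y)$ and $\HH_k=\HH+ke_1$. Define
\[
 \psi(n)=\sum_{x:x_1=n}\tau_\HH(0,x)=\sum_{u:u_1=0}\tau_\HH(ne_1,u),\qquad
 \Psi=\sum_n\psi(n),\qquad\Phi_n=\sum_{u\in B}\tau_\HH(ne_1,u).
\]
Summing $\tau_\HH K\le5\tau_\HH$ over a hyperplane gives
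$\sum_{u:u_1=j}\tau_\HH(ne_1,u)\ge c\Phi_n/L$ for $0\le j\le L$. Also,
$\sum_{v\notin\HH}K_{uv}\ge c$ when $0\le u_1\le L/2$, and
$\tau_\HH\le I+\tau_\HH K$. Therefore
\begin{equation}\label{e:equiv}
 \varphi_\beta(n)\asymp\Phi_n,\qquad
 c\Phi_n/L\le\psi(n)\le\delta_{n,0}+C\Phi_n/L .
\end{equation}
Apply \eqref{e:remove} in $\HH_k$, with $D$ its boundary hyperplane, and sum
over $k$. This gives
\begin{equation}\label{e:WH}
 \sum_{y:y_1=j}\tau_\HH(x,y)\le5\sum_{k\ge0}\psi(x_1-k)\psi(j-k).
\end{equation}
The same bound holds for $\Zd$ in place of $\HH$, with the sum over all
$k\in\mathbb Z$. Let $w(x)=1+x_1/L$ for $x\in\HH$. By \eqref{e:equiv}, the sum
of $\psi$ over an interval of length $RL$ is at most $C\Phi R$, for $R\ge1$.
Hence
\begin{gather}
 \sum_{y\in\HH:\,w(y)\le R}\tau_\HH(x,y)\le C\Phi^2R\,(R\wedge w(x)),\qquad
 \Psi\le\chi_\HH(x)\le C\Phi\,w(x)\Psi,\label{e:W1}\\
 \chi\le5\Psi^2,\qquad\sum_{x:x_1=n}p(x)\le\frac{C\Phi\Psi}{L\chi}.
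 \label{e:W2}
\end{gather}
The lower bound on $\chi_\HH(x)$ is by monotonicity in the domain.

\subsection{The main error estimate}

\begin{lemma}\label{l-err}
Assume \eqref{e:hyp}. Let $(V,X)$ be either $(\Zd,\chi)$ or $(\HH_{-L},\Psi)$.
Then for $n\ge0$,
\[
 \chi_V(ne_1)-\chi_\HH(ne_1)\ge X\big(\varphi_\beta(n)-C_AL^{-d}\big).
\]
\end{lemma}

\begin{proof}
We sum \eqref{e:rev} over $x$, with $S=\HH$ and $o=ne_1$. Since $\chi_V\ge X$
on $V$, the main term is at least $X\varphi_\beta(n)$. For $u\in\HH$, the
function $\mu_u$ vanishes unless $u\in B$. Put
$\nu_u(b)=\mu_u(b)\chi_V(b)/X$. The subtracted term is at most
\begin{equation}\label{e:err}
 5X\sum_z\tau_\HH(o,z)\sum_{u\in B}\tau_\HH(z,u)\,[E_1(z,u)+E_2(z,u)],
\end{equation}
where
\[
 E_1=\sum_b\nu_u(b)\tau_\beta(z-b),\qquad
 E_2=\sum_{u'\in B}\tau_\HH(z,u')\sum_b\nu_u(b)\mu_{u'}(b).
\]
For both choices of $V$, and for $u\in B$ and $R\ge1$,
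\begin{equation}\label{e:nu}
 \mu_u(b)\le C_AU_2(b-u),\qquad\nu_u(b)\le C_AU_3(b-u),\qquad
 \sum_{b:\br{b-u}\le R}\nu_u(b)\le C_AR^2 .
\end{equation}
For $V=\Zd$ these follow from \eqref{e:Hbd}, as $\nu_u=\mu_u$. For
$V=\HH_{-L}$ we also use \eqref{e:W1}. It shows that on the ball in
\eqref{e:nu}, both $\chi_V/X$ and the total mass of $\mu_u$ are at most $C_AR$.

\smallskip\noindent\emph{Bound on $E_1$.}
We always have $E_1\le C_AL^{-d}$. Suppose that $s=\br{z-u}$ is large, and let
$R=s^{6/7}$. The sites with $\br{b-z}\le R$ contribute at most
$C_AL^{-d}s^{3-d}R^2$, by the second bound of \eqref{e:nu}. For the other
sites we use the third bound. Those with $\br{b-u}\le3s$ contribute at most
$C_AL^{-d}s^2R^{2-d}$. The rest, summed over dyadic shells, contribute at most
$C_AL^{-d}s^{4-d}$. Since $d\ge7$ and $w(z)\le2s$,
\[
 E_1\le C_AL^{-d}w(z)^{-16/7}.
\]

\noindent\emph{Bound on $E_2$.}
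The product $\nu_u(b)\mu_{u'}(b)$ is symmetric in $u,u'$. If
$|b-u|\le|b-u'|$, then
$\mu_{u'}(b)\le C_AL^{-d}(\br{u-u'}\vee\br{b-u})^{2-d}$. The third bound of
\eqref{e:nu} therefore gives $\sum_b\nu_u(b)\mu_{u'}(b)\le C_AU_4(u-u')$. As
$\Phi\le A$, we always have $E_2\le C_AL^{-d}$. If $w=w(z)\ge3$, then
$\tau_\HH(z,u')\le C_AL^{-d}w^{2-d}$ on the slab $B$. Splitting the sum over
$u'$ at $\br{u-u'}=R=w^{5/6}$, we obtain
\[
 E_2\le C_AL^{-d}(w^{2-d}R^3+R^{4-d})\le C_AL^{-d}w^{-5/2}.
\]

In \eqref{e:err}, the sum over $u$ now costs a factor $\Phi\le A$. Since
$\frac{16}7>2$, \eqref{e:W1} gives $\sum_z\tau_\HH(o,z)w(z)^{-16/7}\le C_A$.
\end{proof}

\subsection{Proof of Proposition~\ref{p-half}}

Take $L$ so large that the term $C_AL^{-d}$ in Lemma~\ref{l-err} is at most
$1/(8d)$. With $V=\Zd$, the lemma gives $\varphi_\beta(n)\le2$. Hence
$\Phi\le C$, by \eqref{e:equiv}. From now on no constant depends on $A$.

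Let $\ell$ be the least $n\ge0$ with $\varphi_\beta(n)\le1/(4d)$, and let
$\bar\ell=\ell+L$. This is finite, by \eqref{e:equiv} and $\Psi<\infty$. With
$V=\HH_{-L}$, the lemma gives
$\chi_\HH((n+L)e_1)-\chi_\HH(ne_1)\ge\Psi/(8d)$ for $n<\ell$. Since
$\chi_\HH(0)=\Psi$, summation over multiples of $L$ yields
\begin{equation}\label{e:chilow}
 \chi\ge c\Psi\bar\ell/L .
\end{equation}
With \eqref{e:W2}, this gives $\Psi\ge c\bar\ell/L$.

Let $G(v)=\one_{v\notin\Lambda_\ell}\sum_u\tau_{\Lambda_\ell}(0,u)K_{uv}$. This
function is supported in $\Lambda_{\bar\ell}$, and its total mass is at most
$2d\varphi_\beta(\ell)\le\frac12$. By Lemma~\ref{l-two}(a), applied in $\Zd$
and in $\HH$,
\[
 \tau_\beta\le\tau_{\Lambda_\ell}(0,\cdot)+G*\tau_\beta,\qquad
 \psi(n)\le\sum_vG(v)\psi(n+v_1)\quad(n>\bar\ell).
\]
We iterate both bounds, using $\psi(n)\le C/L$ for $n\ge1$. This gives
\[
 \sum_x\tau_\beta(x)e^{c|x|/\bar\ell}\le C\chi,\qquad
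 \psi(n)\le CL^{-1}e^{-cn/\bar\ell}\quad(n\ge1).
\]
In particular $\Psi\le C\bar\ell/L$. Thus $\Psi\asymp\bar\ell/L$, and
\eqref{e:W2} and \eqref{e:chilow} give $\chi\asymp(\bar\ell/L)^2$. In other
words, $\bar\ell\asymp\xi$. Now \eqref{e:flux} and \eqref{e:scale} follow from
the last display, \eqref{e:equiv} and \eqref{e:W2}.\qed

\section{The effective random walk}\label{sec-four}

Here we prove Proposition~\ref{p-four}. Integrals and volumes in
$[-\pi,\pi]^d$ refer to normalised Lebesgue measure.

\subsection{Evolution of the Fourier modes}

We work on an interval $[0,\beta]$ with $\beta\le2$ and
$\epsilon=\epsilon(\beta)\le\frac12$, and use $s=\log\chi$ as the parameter.
Then $\partial_sp=F'/\chi'-p$. By \eqref{e:diff}, $F'/\chi'$ is a probability
distribution bounded by $(1-\epsilon)^{-1}p*p$. Hence
\begin{equation}\label{e:flow}
 \partial_sp\le2\,p*p-p,\qquad\|\partial_sp-p*p+p\|_1\le4\epsilon .
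\end{equation}
The Fourier transform $r_s(k)=\sum_xp_s(x)\cos(k\cdot x)$ therefore obeys
$|\partial_sr+r(1-r)|\le4\epsilon$, with $r_0=\hat J$.

Suppose that $0<\delta\le\frac1{16}$ and $\epsilon\le\delta/16$. Then
$\partial_sr\le-\delta/4$ whenever $\delta\le r\le1-\delta$, and
$\partial_sr>0$ whenever $r\le-\frac12$. So each of the inequalities
$r\le\delta$ and $r\ge-\frac12$ persists once it holds, and
\begin{equation}\label{e:drop}
 r_s(k)\le1-\delta\quad\Longrightarrow\quad
 r_{s'}(k)\le\delta\ \text{ for }s'\ge s+4/\delta .
\end{equation}
For even $n$, let $R_n(s)=p_s^{*n}(0)=\int r_s^n=\|p_s^{*n}\|_\infty$. The
first bound of \eqref{e:flow} gives
\begin{equation}\label{e:Rn}
 \partial_sR_n\le2n\int r_s^{n+1}-nR_n
 \le-\tfrac78nR_n+2n\,\big|\{r_s>\tfrac1{16}\}\big| .
\end{equation}

\subsection{The upper bound}

By \eqref{e:scale}, $p$ has second moment at least $c\xi^2$ and fourth moment
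at most $C\xi^4$. By lattice symmetry,
\begin{equation}\label{e:taylor}
 c\xi^2|k|^2-C\xi^4|k|^4\le1-r_s(k)\le C\xi^2|k|^2 .
\end{equation}
So there are $c_1,\delta>0$ such that $r_s(k)\le1-\delta$ when $|k|\xi=c_1$.
The formula for $\hat J$ in terms of Dirichlet kernels shows that, for large
$L$,
\[
 -\tfrac12\le\hat J(k)\le\frac C{L|k|},\qquad
 1-\hat J(k)\ge c\,(L^2|k|^2\wedge1).
\]
We decrease $\delta$ so that $\delta\le\frac1{16}$, and so that
$\hat J(k)\le1-\delta$ for $|k|\ge c_1/L$. Then we take $L$ large enough that
$\epsilon\le\delta/16$.

Since $\xi=Le^{s/2}$, every $k$ with $|k|\xi\ge c_1$ has satisfied
$r(k)\le1-\delta$ at some time up to $s$. It follows that there is a $C_2$ with
\begin{equation}\label{e:high}
 -\tfrac12\le r_s(k)\le\tfrac1{16}\qquad\text{for }|k|\ge C_2/\xi .
\end{equation}
For $s\ge4/\delta$ we have used \eqref{e:drop}. For smaller $s$ we have used
the decay of $\hat J$ and the persistence of $r\le\delta$. Now \eqref{e:Rn}
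with $n=2d$, together with $R_{2d}(0)\le L^{-d}$, gives $R_{2d}\le C\xi^{-d}$.
With $N=4d$, \eqref{e:scale} then gives
\[
 p^{*N}(x)\le2R_{2d}\sum_{|y|\ge|x|/2}p^{*2d}(y)\le C\xi^{-d}e^{-c|x|/\xi}.
\]

To return to $F$, we integrate $(F^{*j})'\le jF^{*(j+1)}$ repeatedly, and
obtain
\[
 F_\beta\le\sum_{j=1}^{N-1}\beta^{j-1}J^{*j}
 +(N-1)\int_0^\beta(\beta-b)^{N-2}F_b^{*N}\,db .
\]
The sum is at most $CL^{-d}\one_{|x|\le CL}$. In the integral we substitute
$y=\chi(b)$. By \eqref{e:diff}, $\beta-b\le2/y$ and $db\le2y^{-2}dy$. The
integral is therefore at most
\[
 CL^{-d}\int_1^{\chi(\beta)}y^{-d/2}e^{-c|x|/(L\sqrt y)}\,dy
 \le CU_2(x)e^{-c|x|/(2\xi)} .
\]
This proves Proposition~\ref{p-four}(i).

\subsection{The lower bound}

Now $s$ ranges over $[0,\infty)$. Fix $s$, and let $\xi=Le^{s/2}$. For
$|x|\le\xi/C_2$ and even $n\ge2d$, \eqref{e:taylor} and \eqref{e:high} give
\[
 p_s^{*n}(x)\ge\frac12\int_{|k|\le C_2/\xi}r_s^n-2^{2d-n}R_{2d}
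 \ge(cn^{-d/2}-C2^{-n})\,\xi^{-d}.
\]
Fix $n$, depending only on $d$, so that the right side is positive.

The solution of $\partial_u\bar p=\bar p*\bar p-\bar p$ with $\bar p_0=p_s$ is
$\bar p_u=\sum_{j\ge1}e^{-u}(1-e^{-u})^{j-1}p_s^{*j}$. By \eqref{e:flow} and
Gronwall's inequality, $\|p_{s+u}-\bar p_u\|_1\le C\epsilon$ for $1\le u\le2$.
Hence $p_{s+u}\ge c\xi^{-d}$ at all but $C\epsilon\xi^d$ sites of the ball of
radius $\xi/C_2$. For large $L$, it follows that
\[
 (p_{s+u}*p_{s+u})(x)\ge c\xi^{-d}\qquad(|x|\le\xi/(2C_2),\ 1\le u\le2).
\]

Given $x$, choose $s$ so that $\xi=L\vee2C_2|x|$. For $1\le u\le2$ we then have
$\chi\asymp\br x^2$, and $\beta$ runs over an interval of length at least
$c\br x^{-2}$. On this interval, \eqref{e:diff} and \eqref{e:Hbd} give
\[
 F'(x)\ge(c-C_AL^{-d})\,U_4(x).
\]
Integration, followed by \eqref{e:tauF}, gives $\tau_{\beta_c}(x)\ge cU_2(x)$.
This proves Proposition~\ref{p-four}(ii).

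\subsection{The nearest-neighbour model}

In this subsection all constants are absolute. Let $\delta=\frac1{18}$, so that
$\epsilon\le\delta/16$, and let $s_0=4/\delta$. Since
$1-\cos3\vartheta\le9(1-\cos\vartheta)$, the bound $r_s(3k)\le\frac12$ implies
$r_s(k)\le1-\delta$. By \eqref{e:drop} and induction, if
$\hat J(3^ik)\le\frac12$ for some $1\le i\le j$, then $r_s(k)\le\delta$ for
$s\ge js_0$. Thus, for $s\ge js_0$ and $j\geq 1$,
\[
 \big|\{r_s>\tfrac1{16}\}\big|\le
 \Big|\Big\{k:\sum_{l=1}^d\sum_{i=1}^j\cos(3^ik_l)>\frac{dj}2\Big\}\Big|
 \le e^{-dj/8}.
\]
The last step is the exponential Markov inequality with $\lambda=\frac12$.
Indeed, $e^{\lambda\cos\vartheta}\le\cosh\lambda+\sinh\lambda\cos\vartheta$, and
the Riesz product $\prod_{i=1}^j(\cosh\lambda+\sinh\lambda\cos3^i\vartheta)$ has
mean $\cosh^j\lambda\le e^{j\lambda^2/2}$. For $s<s_0$, we use instead
$|\{r_s>\frac1{16}\}|\le|\{\hat J>\delta\}|\le C/d$, which is Chebyshev's
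inequality.

For large $d$, we conclude that $|\{r_s>\frac1{16}\}|\le Cd^{-1}e^{-4s}$ for
all $s$. By \eqref{e:Rn}, $R_4\le Cd^{-1}e^{-7s/2}$, that is,
\[
 F^{*4}(0)\le Cd^{-1}\chi^{1/2}.
\]
Also $\int\chi^{1/2}d\beta\le2\int_1^\infty y^{-3/2}dy=4$, and
$J^{*j}(0)\le1/(2d)$. We integrate $(F^{*j})'\le jF^{*(j+1)}$ for $j=3,2,1$ in
turn, and obtain $F^{*j}(0)\le C/d$ for these $j$. Since $\tau_\beta\le I+2F$,
this gives $\epsilon(\beta)\le C/d$, which is
Proposition~\ref{p-four}(iii).\qed

\section{Cluster size and magnetisation}\label{sec-exp}

Here we prove Proposition~\ref{p-exp}. The bounds on $\chi$ in \eqref{e:gamma}
follow by integration from Proposition~\ref{p-diff}, and they imply
$\beta_c\ge1$. The bound \eqref{e:tri} is also available.

\subsection{The cluster size}

We bound the rate at which the law of a cluster changes with $\beta$. For
percolation, arguments of this kind appear in \cite{New86,DM23,Hut22}; see
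\cite{EGPS25} for $q=2$.

Work in a box with $\beta<\beta_c$, and explore from $0$. Let
$Y(\sigma)=\phi_\sigma(|\cG|\ge n)$. Let $\cD$ be the derivative at $\lambda=1$
under the scaling $(K,h)\mapsto(\lambda K,\lambda h)$. It commutes with
$\Delta_v$, and $\cD\partial_v=\partial_v\cD-\partial_v$. From $\cL_vY=0$ we get
\[
 \cL_v\cD Y=-(\rho_v+t\cD m_v)\Delta_vY,\qquad
 \cL_v(Y^2)=\rho_v(\Delta_vY)^2 .
\]
When $h=0$, we have $\cD Y=0$ and $Y\in\{0,1\}$. Write
$y(\beta)=Y(\sigma_0)=\phi(|\cC(0)|\ge n)$. Since $\cD m_v\geq 0$,
\eqref{e:dyn} and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:fisher}
 \beta y'(\beta)\le\sqrt{y(\beta)\,\mathcal I},\qquad
 \mathcal I=\E\int_0^T\rho_{v_s}(1+\cD m_{v_s})^2\,ds .
\end{equation}

Along this exploration, $h_u\le\sum_{x\notin W}K_{xu}$. Hence \eqref{e:comp},
\eqref{e:conc} and Lemma~\ref{l-two}(b) give
\[
 \cD m_v\le\sum_{u\in W}\kappa_{vu}\Big(h_u+\sum_{x\in W}K_{ux}m_x\Big)
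 \le5\sum_{x\in V}\tau(v,x)m_x .
\]
Therefore $1+\cD m_v\le6\,\phi_{\sigma^v}[\sum_{x\in\cG}\tau(v,x)]$. By Jensen's
inequality, \eqref{e:jump} and Lemma~\ref{l-two}(c),
\begin{align*}
 \mathcal I&\le36\sum_{v,x,x'}P(0,v,x,x')\tau(v,x)\tau(v,x')\\
 &\le36\chi\sum_z\big[\tau_\beta^{*2}(z)^3
   +2\tau_\beta(z)\tau_\beta^{*2}(z)\tau_\beta^{*3}(z)\big].
\end{align*}
The matrix $\one_{x\con y}$ is positive semidefinite, so $\hat\tau_\beta\ge0$.
Thus $\tau_\beta^{*3}(z)\le\tau_\beta^{*3}(0)$. The Hausdorff--Young inequality
gives $\sum_z\tau_\beta^{*2}(z)^3\le\tau_\beta^{*3}(0)^2$. By \eqref{e:tri},
$\mathcal I\le C\chi\le C/(\beta_c-\beta)$.

We integrate \eqref{e:fisher} from $\beta\ge\frac12$ to $\beta_c$, and use
Markov's inequality at $\beta$:
\[
 \sqrt{y(\beta_c)}\le\sqrt{\chi(\beta)/n}+C\sqrt{\beta_c-\beta}.
\]
Take $\beta_c-\beta=\frac12n^{-1/2}$ and let the box grow. We conclude that
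\begin{equation}\label{e:tail}
 \phi^0_{\beta_c}(|\cC(0)|\ge n)\le Cn^{-1/2},\qquad
 \phi^0_{\beta_c}[|\cC(0)|\wedge n]\le C_1\sqrt n .
\end{equation}
With $C,C_1\geq 1$, these hold for all real $n>0$.

For the lower bound, choose $\beta$ with $\chi=2C_1\sqrt n$. Since
$\phi^0_\beta[|\cC(0)|^2]\le\chi^3$,
\[
 \chi\le C_1\sqrt n+\big(\chi^3\phi^0_{\beta_c}(|\cC(0)|\ge n)\big)^{1/2}.
\]
So the probability is at least $1/(4\chi)$. This completes the proof of
\eqref{e:gamma}.

\subsection{The magnetisation}

Let $q<2$ and $\beta<\beta_c$, and put
\[
 R=2+\sup_{h>0}M(\beta,h)^2/h .
\]
This is finite, because $M\le1\wedge\chi h$ by \eqref{e:conc}. We must bound it
uniformly in $\beta$. In a box $\Lambda$ with constant field $h>0$, let
$\bar m(h)=|\Lambda|^{-1}\sum_xm_x$. In this subsection a prime denotes $d/dh$.
We have $|\Lambda|(1-\bar m)=N_{\zeta_1}+N_{\zeta_2}$, where
\[
 \zeta_1(\cK)=|\cK|\one_{|\cK|\le n},\qquad
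 \zeta_2(\cK)=|\cK|\one_{|\cK|>n},
\]
and $n>0$ is to be chosen. Given $\cG$, the other clusters are dominated by
those of $\phi^0_{\beta_c}$, so \eqref{e:tail} applies to them.

\smallskip\noindent\emph{Small clusters.}
The probability that $\cK\subset\Lambda$ is a cluster not containing $g$ is
$Z_{\Lambda\setminus\cK}/Z_\Lambda$ times a factor independent of $h$. Let
$\tilde m$ and $\tilde\kappa$ refer to the model on $\Lambda\setminus\cK$ with
field $h$. Minus the logarithmic derivative of this probability equals
\[
 \sum_{x\in\cK}(1+tm_x)+t\sum_{x\notin\cK}(m_x-\tilde m_x).
\]
By concavity, $\sum_x\tilde\kappa_{xu}\le\tilde m_u/h\le M/h$. Hence, by
\eqref{e:comp} and \eqref{e:conc},
\[
 \sum_{x\notin\cK}(m_x-\tilde m_x)
 \le\sum_{x,u\notin\cK}\tilde\kappa_{xu}\sum_{v\in\cK}K_{uv}m_v
 \le2|\cK|M^2/h .
\]
So minus the logarithmic derivative is at most $2R|\cK|$, and \eqref{e:tail}
gives $-N_{\zeta_1}'\le2C_1R\sqrt n\,|\Lambda|$. At a given $h$ we choose
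$\sqrt n=\bar m'/(4C_1R)$. Then
\begin{equation}\label{e:large}
 -N_{\zeta_2}'\ge\tfrac12\bar m'\,|\Lambda| ,
\end{equation}
where the derivative is taken with $n$ fixed.

\smallskip\noindent\emph{Large clusters.}
We have
\[
 N_{\zeta_2^{3/2}}=\sum_x\phi\big[|\cC(x)|^{1/2};\ |\cC(x)|>n,\ x\notin\cG\big].
\]
By \eqref{e:kap}, $\sum_x\phi[|\cC(x)|;x\notin\cG]\le\bar m'|\Lambda|$. Thus
clusters larger than $(\bar m')^2$ contribute at most $|\Lambda|$. There are at
most $C\log R$ dyadic ranges of sizes between $n$ and $(\bar m')^2$. By
\eqref{e:tail}, each contributes at most $C|\Lambda|$. Therefore
$N_{\zeta_2^{3/2}}\le C|\Lambda|\log R$.

\smallskip
We insert this bound and \eqref{e:large} into \eqref{e:cubic}, and obtain
\[
 -\bar m''\ge\alpha\,(\bar m')^3,\qquad\alpha=\frac{c\,(2-q)}{\log^2R}.
\]
Equivalently, $(1/\bar m')'\ge\alpha\bar m'$. Since $\bar m(0)=0$, one
integration gives $\bar m\bar m'\le1/\alpha$, and a second gives
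$\bar m^2\le2h/\alpha$. As $\Lambda$ grows, $\bar m\to M(\beta,h)$. Hence
\[
 R\le2+\frac{C\log^2R}{2-q}.
\]
This bounds $R$ in terms of $q$ alone, and completes the proof of
Proposition~\ref{p-exp}.\qed

\end{document}
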